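\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{pf}[1][Proof]{\par\noindent{\it #1:} }{\hfill$\square$\par\medskip}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}\newcommand{\D}{\mathcal D}\newcommand{\PP}{\mathcal P}
\newcommand{\E}{\mathcal E}\newcommand{\V}{\mathcal V}\newcommand{\X}{\mathcal X}
\newcommand{\UU}{\mathcal U}\newcommand{\OO}{\mathcal O}
\newcommand{\Kh}{\hat K}\newcommand{\St}{\tilde S}
\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf The Period Space for Enriques Surfaces over the Integers}

\medskip
\noindent MSC: 14J28 (14G17, 14G35, 14J27)

\bigskip\noindent
Horikawa [10] and Namikawa [23] proved that complex Enriques surfaces are classified by their periods. Allcock ([1], thm.~2) gave their theorem its simplest form: the isomorphism classes are the points of $(\D-H)/\Gamma$. Here $\Gamma$ is the isometry group of the odd unimodular lattice $I_{2,10}$, $\D$ is its period domain, and $H$ is the union of the hyperplanes orthogonal to the vectors of norm $-1$. Our aim is to free this statement from the complex numbers. We write down a model of $(\D-H)/\Gamma$ over $\Z$, and show that over every algebraically closed field its points classify the Enriques surfaces that are not simply connected (theorem~2). In characteristic $\ne2$ these are all Enriques surfaces. In characteristic~2 they are the ordinary ones, also called singular or $\mu_2$-surfaces, and the period space turns out to be affine 10-space minus a line (corollary~10). In every odd characteristic one may use the canonical model of the Shimura variety instead, so that Allcock's statement holds unchanged (theorem~12). We also obtain a criterion for good reduction, and find that exactly $q^{10}-q$ of these surfaces have moduli in $\F_q$, for every $q$.

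The earlier Torelli theorems in positive characteristic that we know of concern surfaces with a supersingular K3 cover [3], surfaces described by the periods of their canonical lifts [14], and simply connected surfaces [8]. We do not treat the simply connected ones. Our starting point is Kond\=o's observation [13] that $\D/\Gamma$ is also a moduli space of K3 surfaces polarized by $U\oplus D_8(-1)$. We pass from an Enriques surface to its K3 partner by forming a Jacobian twice, using formulas with integer coefficients.

\medskip
We keep the notation of [1]. Thus $K=E_8(-2)\oplus U(2)\oplus U$ is the anti-invariant lattice of an Enriques involution, and $\Kh\cong I_{2,10}$. The even sublattice of $\Kh$ is $\Kh^e=K^*(2)\cong E_8(-1)\oplus U\oplus U(2)$, and all three lattices have isometry group $\Gamma$ ([1], lemma~1).

Throughout, $k$ is an algebraically closed field, and {\it an Enriques surface means one that is not simply connected}. The universal cover of such a surface $S$ is a K3 surface $\St$ with a free involution $\iota$. We write $R$ for a complete discrete valuation ring of characteristic~0 with algebraically closed residue field, and we pass to finite extensions of $R$ without comment. A {\it smooth model} is a smooth proper algebraic space over $R$ whose fibers are Enriques surfaces. We use the following known facts.

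\begin{itemize}
\item[(a)] Every genus one fibration on $S$ is elliptic. The half-fibers are the effective, nef, primitive divisors of square~0, and they pull back to fibers of elliptic fibrations on $\St$. For every half-fiber $F_1$ there is a half-fiber $F_2$ with $F_1F_2=1$ ([6]; [20], secs.~1--2).
\item[(b)] Deformations of $S$ are unobstructed, also in mixed characteristic, and have 10 parameters. Every $S$ is the closed fiber of a smooth model, and line bundles on the closed fiber of a smooth model extend [15].
\item[(c)] A family over $R$ of surfaces with rational double points has a simultaneous minimal resolution [2]. Smooth models with isomorphic generic fibers have isomorphic closed fibers ([22], [16]). A smooth model can be changed by flops so that a given ample class on the generic fiber becomes nef on the closed fiber ([16], sec.~4).
\item[(d)] An elliptic surface and its Jacobian have the same $\chi(\OO)$. The torsors without multiple fibers under an elliptic K3 surface with section are classified by its Brauer group. For a rational elliptic surface with section, any finite collection of local torsors comes from a global torsor that is locally trivial elsewhere ([6], ch.~V).
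\item[(e)] The 2-torsion in the Brauer group of a K3 surface is finite if the characteristic is not~2 or the surface is ordinary. (In the second case $H^2_{\rm fl}(\mu_2)=H^1(\Omega^1_{\log})$ is finite by [4], sec.~7.)
\end{itemize}

We now define the period space. Consider Weierstrass equations
\begin{equation}\label{W}
y^2+A_1xy+A_3y=x^3+A_2x^2+A_4x+A_6
\end{equation}
whose coefficients are polynomials in $z$, with $\deg A_1\le1$, $\deg A_3\le3$ and
$$A_2=16z^3+\cdots,\qquad A_4=8\rho z^5+\cdots,\qquad A_6=\rho^2z^7+\cdots.$$
Here $\rho$ is a further parameter and the dots are terms of lower degree. Put $\xi=4x+\rho z^2$ and $\eta=4(2y+A_1x+A_3)$. Then \eqref{W} becomes
\begin{equation}\label{cubic}
\eta^2=\xi^3+a\xi^2+b\xi+c,
\end{equation}
where, with $B_2=A_1^2+4A_2$, $B_4=A_1A_3+2A_4$ and $B_6=A_3^2+4A_6$,
\begin{gather*}
a=B_2-3\rho z^2,\qquad b=8B_4-2\rho z^2B_2+3\rho^2z^4,\\
c=16B_6-8\rho z^2B_4+\rho^2z^4B_2-\rho^3z^6.
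\end{gather*}
So $a=64z^3+\cdots$, $\deg b\le4$ and $\deg c\le6$. Write $b_j,c_j$ for the coefficients of $z^j$ in $b,c$. Let $\PP$ be the affine $\Z$-scheme of equations \eqref{W} for which
$$c_6=0\qquad\hbox{and}\qquad \Psi=b_4^2-256c_5\ \hbox{ is invertible.}$$
Let $\PP_0$ be the open subscheme where \eqref{W} is minimal at every finite value of $z$. The 11-dimensional group $G$ of substitutions
$$z\mapsto\lambda^2z+\mu,\quad x\mapsto\lambda^6x+r_2(z),\quad y\mapsto\lambda^9y+r_1(z)x+r_3(z)\qquad(\deg r_i\le i)$$
acts on both, and multiplies $\Psi$ by $\lambda^{-8}$.

\begin{lemma}
{\rm(i)} $\PP$ is smooth over $\Z$, with geometrically irreducible fibers of dimension $21$. Its members have nonzero discriminant and finite stabilizer in $G$.

{\rm(ii)} In characteristic $\ne2$, the $G(k)$-orbits on $\PP_0(k)$ are the isomorphism classes of elliptic K3 surfaces with a section and a marked fiber of type $I_4^*$, and every isomorphism comes from $G$. The remaining orbits on $\PP(k)$ are those of $\eta^2=\xi^3+(64z^3+\alpha z^2)\xi^2+z^4\xi$, with $\alpha$ unique up to sign.

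{\rm(iii)} In characteristic $2$, the $G(k)$-orbits on $\PP_0(k)$ are the isomorphism classes of ordinary elliptic K3 surfaces with a section and a marked fiber of type $II^*$. Every orbit on $\PP(k)$ contains exactly one equation
\begin{equation}\label{two}
y^2+zxy+\alpha_3y=x^3+\alpha_2x^2+\alpha_4x+z^7+d_6z^6+\dots+d_1z+d_0
\end{equation}
with $\alpha_i,d_i\in k$. It lies outside $\PP_0$ just if all these constants except possibly $d_6$ vanish.

{\rm(iv)} An element of $G({\rm Frac}\,R)$ that carries a point of $\PP(R)$ to a point of $\PP(R)$ lies in $G(R)$.
\end{lemma}

\begin{pf}
Let $A_{11}$ be the coefficient of $z$ in $A_1$. Modulo~2 we have $\Psi=\rho^4$ and $c_6=\rho^2(\rho+A_{11}^2)$. So $c_6=0$ can be solved for $\rho$ in characteristic~2, and for the $z^6$ coefficient of $A_6$ otherwise. This proves the first sentence of (i). The second will follow from the discriminants and normal forms below.

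Suppose the characteristic is not~2. The cubic \eqref{cubic} has discriminant $2^{12}\Psi z^{14}+\cdots$. By Tate's algorithm our conditions describe, up to scaling, the equations with a fiber of type $I_4^*$ at $z=\infty$ that define K3 surfaces when minimal. Leading terms show that a substitution $\xi\mapsto\xi+r(z)$ preserves the degree bounds only if $\deg r\le1$. Hence every isomorphism comes from $G$. Each equation can be brought to the {\it normal form}
$$A_1=A_3=0,\qquad \rho=0,\qquad \Psi=1,\qquad c_5=c_4=a(0)=0 .$$
The first three conditions are linear. For the others we scale, and then substitute $\xi\mapsto\xi+rz$, $\xi\mapsto\xi+r'$ and $z\mapsto z+\mu$, solving in turn
\begin{equation}\label{monic}
\lambda^8=\Psi,\qquad 64r^2+b_4r+c_5=0,\qquad b_4r'+c_4=0,\qquad a(\mu)=0.
\end{equation}
Each of these equations has invertible leading coefficient. Since the discriminant has degree 14, there is at most one non-minimal point. If it is $z=0$, then a unique shift of $\xi$ by a linear polynomial makes $a,b,c$ divisible by $z^2,z^4,z^6$. Scaling gives the equation in (ii).

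In characteristic~2 we have $A_{11}\ne0$, $\deg A_2\le2$, $\deg A_4\le4$ and $A_6=A_{11}^4z^7+\cdots$, and the discriminant has degree 13. By Tate's algorithm these degrees describe a fiber of type $II^*$ at infinity, and $A_{11}$ is the Hasse invariant. Any equation with these degrees and $A_{11}\ne0$ can be scaled and translated so that $A_1=z$ and $A_6$ is monic. We then use $r_2,r_1,r_3$ in turn to make $A_3,A_2,A_4$ constant. Given an isomorphism between two equations \eqref{two}, compare $A_1,A_3,A_2,A_4,A_6$ in that order: it must be the identity or the inversion, and both fix the equation. Non-minimality can occur only at the zero $z=0$ of $A_1$. The same comparison, made modulo $z^i$ for $A_i$, shows that it occurs just as stated.

For (iv), the behavior of $\Psi$ shows that $\lambda$ is a unit. The covariant $a^2-3b$ has degree~6, and its reduction has degree 6 or~4. So for each of the two equations at least four of its six roots are integral. Thus $z\mapsto\lambda^2z+\mu$ carries some integral root to an integral root, and $\mu\in R$. Finally, both discriminants are units at the generic point of the closed fiber of ${\rm Spec}\,R[z]$. So the $r_i$ are integral there, and hence lie in $R[z]$.
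\end{pf}

\noindent Here is the Torelli theorem over $\Z$.

\begin{theorem}
For every algebraically closed field $k$ there is a bijection $S\mapsto Y(S)$ from the isomorphism classes of (non-simply connected) Enriques surfaces over $k$ onto $\PP_0(k)/G(k)$. These bijections commute with embeddings of fields and have the following properties.

{\rm(i)} The periods of K3 surfaces identify $\PP_0(\C)/G(\C)$ with $(\D-H)/\Gamma$, and then $Y(S)$ is the period of $S$.

{\rm(ii)} An Enriques surface $S$ over ${\rm Frac}\,R$ acquires a smooth model over a finite extension of $R$ if and only if $Y(S)$ is represented by a point of $\PP_0$ over such an extension. The reduction of this point then represents $Y$ of the closed fiber.
\end{theorem}

\noindent By (b), these properties determine the bijection: one lifts $S$, takes its period, and reduces. The proof needs seven more lemmas. The first is the classical formula for the Jacobian of a binary quartic, in integral form (compare [7]).

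\begin{lemma}
Let $g$ be a linear form and $h,C$ quadratic forms in three variables, over a normal domain of characteristic $0$. Let $D(x)$ be the determinant of the $4\times4$ Hessian matrix of $y^2+gy-h-xC$, and $\Pi(x)$ the Pfaffian of its entries above the diagonal. Then $D=\Pi^2+4\Theta$ for a polynomial $\Theta(x)$. If $C=T_1^2-T_0T_2$, then the Weierstrass curve $y^2+\Pi y=\Theta$ is smooth exactly where the curve $y^2+gy-h=C=0$ is, and there it is its Jacobian.
\end{lemma}

\begin{pf}
Expanding the determinant gives $D\equiv\Pi^2\pmod 4$. Put $f=g^2+4h$. Completing the square shows that $-16D$ is half the Hessian determinant of $f+4xC$. If $C=T_1^2-T_0T_2$ and $f(1,T,T^2)=\sum q_iT^i$, then $16D$ is the resolvent cubic
\begin{equation}\label{res}
\xi^3+q_2\xi^2+(q_1q_3-4q_0q_4)\xi+q_0q_3^2+q_1^2q_4-4q_0q_2q_4,
\end{equation}
where $\xi$ is $4x$ minus the $T_0T_2$ coefficient of $f$. So the two curves have the same discriminant, and the claim holds over the fraction field. The discriminant detects smoothness in every characteristic ([9], thm.~4.4), and an elliptic scheme over a normal base is determined by its generic fiber.
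\end{pf}

Next we put Horikawa's model of an Enriques surface in integral form. Let $\iota$ act on $\mathbb P^1\times\mathbb P^1$ by $(\tau,\sigma)\mapsto(-1-\tau,-1-\sigma)$, and set
$$t=\tau^2+\tau,\quad s=\sigma^2+\sigma,\quad w=2\tau\sigma+\tau+\sigma,\quad u=2\tau+1,\quad\beta=u^2=1+4t.$$
The invariant polynomials of bidegree at most $(2,2)$ have basis $1,t,s,ts,w$. Those of bidegree at most $(4,4)$ have basis $t^is^j$ ($i,j\le2$) and $wt^is^j$ ($i,j\le1$). For $g$ and $h$ of these two kinds consider the double cover
$$y^2+gy=h,\qquad \iota(y)=-g-y.$$
Regard $f=g^2+4h$ as a form of bidegree $(4,4)$. Let $\Phi$ be the product of its values at the four points $\tau,\sigma\in\{\infty,-1/2\}$, written in primitive integer coordinates. Then $\iota$ acts freely on the cover just if $\Phi\ne0$. Let $\E\subset\mathbb A^{18}_\Z$ be the open set where $\Phi\ne0$ and the cover has only rational double points. A point of $\E(k)$ {\it defines} an Enriques surface, namely the minimal resolution of the quotient by $\iota$. The functions $t$ and $s$ are elliptic fibrations on it, whose half-fibers have intersection number~1.

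\begin{lemma}
Let $F_1,F_2$ be half-fibers with $F_1F_2=1$ on the closed fiber $S$ of a smooth model over $R$. Then some point of $\E(R)$ defines both fibers of the model, with $t$ and $s$ extending the pencils $|2F_1|$ and $|2F_2|$. The equations over the residue field that define $(S,F_1,F_2)$ form a family of dimension at most $8$, and each is the reduction of such a point of $\E(R)$.
\end{lemma}

\begin{pf}
Extend $\OO(F_i)$ over the model and pull it back to the double cover. On $\St$ it has $h^0=2$, $h^1=0$ and no base points, and the invariant sections form a line. So its sections over $R$ form a free $R[\iota]$-module of rank one. This gives an equivariant map to $\mathbb P^1\times\mathbb P^1$ of degree~2. Its Stein factorization is a flat double cover whose fibers have rational double points and trivial canonical class. It therefore has an equation $y^2+gy=h$ with the stated bidegrees. The action of $\iota$ on it is free, since an involution of a tree of rational curves has a fixed point.

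Let $\nu$ be $\iota$ followed by the exchange of sheets. As $\iota$ exchanges the sheets over $\tau=\sigma=-1/2$ on the generic fiber, $\nu(y)-y$ is a polynomial. It is a cocycle with values in the polynomials of bidegree at most $(2,2)$. This module is the sum of a trivial module and a free $R[\iota]$-module, as one sees from the basis $\tau^2+\tau$, $\tau^2$, $(\tau+1)^2$ in each variable. So its $H^1$ vanishes and we may suppose $\nu(y)=y$. Then $g$ and $h$ are invariant.

Two equations for $(S,F_1,F_2)$ differ by automorphisms of the two lines commuting with $\iota$, by a rescaling of $y$, and by the addition of an invariant polynomial to $y$. These depend on $1+1+1+5$ parameters, and they all lift to $R$.
\end{pf}

We now construct $Y$. The relation among the invariants is $C=w^2+w-\beta s-t=0$. Homogenize $g,h,C$ as forms in $(r,s,w)$ with coefficients polynomial in $t$. Let $D(t,z)$ be the determinant of lemma~3, with $z$ in place of $x$. In the variables $s'=s+r/4$ and $w'=w+r/2$ we have $C=w'^2-\beta rs'$. Write $f=f_{rr}r^2+f_{rs}rs'+\dots+f_{ww}w'^2$. Then $f_{rr},f_{rs},f_{ss}$ have degree at most 2 in $t$, while $f_{rw},f_{sw}$ have degree at most~1 and $f_{ww}$ is constant. With $n=f_{rs}-4\beta z$ we find
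$$16D=(f_{ww}+4z)(n^2-4f_{rr}f_{ss})-nf_{rw}f_{sw}+f_{rr}f_{sw}^2+f_{ss}f_{rw}^2 .$$
Hence
\begin{equation}\label{D}
D=4\beta^2z^3+\beta D_2z^2+D_1z+D_0,\qquad \deg D_2\le2,\quad \deg D_1,\deg D_0\le4,
\end{equation}
where $D_2$ is integral because $\beta$ is primitive. Also, the quartic $\phi=D_2^2-16D_1$ differs from $16f_{rr}f_{ss}$ by $\beta$ times a polynomial of degree at most~2. Since $f_{rr}$ and $f_{ss}$ are the restrictions of $f$ to $\sigma=-1/2$ and $\sigma=\infty$, we get
\begin{equation}\label{Phi}
\Phi=4^4\phi(-1/4)\cdot\phi_4,
\end{equation}
where $\phi_4$ is the $t^4$ coefficient of $\phi$. The Pfaffian has the form $a_1z+a_3$ with $\deg a_1\le1$ and $\deg a_3\le2$. So $y^2+\Pi y=\Theta$ reads
$$J':\qquad y^2+(a_1z+a_3)y=\beta^2z^3+(ta_1^2+\beta a_2)z^2+a_4z+a_6,$$
with $\deg a_2\le2$ and $\deg a_4,\deg a_6\le4$. Let $\V$ be the affine $\Z$-scheme of all equations $J'$ with these degrees for which \eqref{Phi} is invertible. To give a point of $\V$ over a torsion-free ring is to give a polynomial \eqref{D} with $\Phi$ invertible, together with a square root $a_1z+a_3$ of it modulo~4. We have defined a morphism $\E\to\V$.

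To $v\in\V$ we attach two more surfaces. The first is
$$J:\qquad y^2+a_1xy+a_3y=x^3+a_2x^2+a_4x+ta_3^2+\beta a_6 .$$
It is the quadratic twist of $J'$ by the cover $\tau\mapsto t$, the isomorphism $J'\to J$ over the $\tau$-line being
\begin{equation}\label{twist}
(z,y)\mapsto\bigl(\beta z,\ u(y-\tau a_1z)+\tau a_3\bigr).
\end{equation}
The fibers of $J$ at the branch points are smooth or nodal. Indeed, in characteristic $\ne2$ the branch points are $-1/4$ and $\infty$, and the fibers there are $y^2=x(4x^2+D_2x+D_1)$ with $\phi\ne0$. In characteristic~2 the only branch point is $\infty$, and $\Phi=a_{11}^8$, where $a_{ij}$ denotes the $t^j$ coefficient of $a_i$.

For the second, regard $J'$ as a quartic in $t$ over the $z$-line. Apply lemma~3 with $T_i=t^i$, writing $t^2$ as $T_1^2$ on the right side of the equation. Call the resulting Weierstrass equation $Y(v)$. For $e\in\E$ we write $Y(e)$ for $Y$ of its image in $\V$.

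\begin{lemma}
The map $v\mapsto Y(v)$ is a morphism $\V\to\PP$. For $v\in\V(k)$, the equation $Y(v)$ lies in $\PP_0$ if and only if $J$ is minimal with nonzero discriminant. In this case $J'$ is birational to a K3 surface.
\end{lemma}

\begin{pf}
Expand $D=\sum q_iT^i$ with $T=t+1/4$. By \eqref{D} the degrees of $q_0,\dots,q_4$ in $z$ are at most $1,2,3,2,1$. Let $l_i$ be the coefficients in these degrees, so that $l_2=64$. Then \eqref{res} has the shape \eqref{cubic} with $c_6=0$ and
$$\Psi=(l_1^2-256l_0)(l_3^2-256l_4)=16\phi(-1/4)\cdot16\phi_4=\Phi .$$
Translating the variable of a quartic only translates its resolvent. So the cubic of $Y(v)$ comes from this one by putting $\xi=4x+({\rm polynomial\ in\ }z)$. That polynomial has degree at most~2, because the coefficients of the square terms of both cubics begin with $64z^3$. Let $\rho$ be its $z^2$ coefficient. Its other terms affect neither the shape \eqref{cubic} nor $\Psi$. The Pfaffian shows that $\deg A_1\le1$ and $\deg A_3\le3$, and then $A_2,A_4,A_6$ have the required leading terms. Finally $\rho$ is integral since $\rho^2$ is.

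If $J$ is minimal with nonzero discriminant, then Tate's algorithm gives $J'$ fibers of type $I_n^*$ at the branch points, and $J'$ is birational to a K3 surface. Otherwise either the Weierstrass equation of $J'$ is not minimal, or its generic $t$-fiber is a nodal cubic. In both cases a resolution has $\chi(\OO)\le1$. Since $Y(v)$ is the Jacobian of the $z$-fibration on $J'$, the lemma follows from (d).
\end{pf}

Let $\Sigma$ be the fixed scheme of $\iota$ on the $\tau$-line. It is the divisor of $u$, regarded as a section of $\OO(2)$; in characteristic~2 it is $2\cdot\infty$. Regarding $x$ and $y$ as sections of $\OO(4)$ and $\OO(6)$, we have a point $\epsilon=(0,\tau a_3)$ of $J$ over $\Sigma$.

\begin{lemma}
{\rm(i)} If $e\in\E(k)$ defines $S$, then $J$ is the Jacobian of the fibration $t$ on $S$. Over the part of $\Sigma$ where $J$ is smooth, $\iota$ acts on $\St$ as translation by $\epsilon$.

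{\rm(ii)} Let $v,v'\in\V(k)$. Suppose that an isomorphism between their Weierstrass models $J$ over the $t$-line matches the points $\epsilon$ on the smooth fibers. Then it changes $z=x/\beta$ by an affine substitution with constant coefficients. Hence $Y(v)\cong Y(v')$, compatibly with the fibers at infinity.
\end{lemma}

\begin{pf}
(i) The substitution $(r,s,w)=(T_0,\,T_1+T_2,\,uT_1+\tau T_0)$ has determinant $\pm u$ and carries $C$ to $\beta(T_1^2-T_0T_2)$. So lemma~3, applied to $\St$ as a quartic in $\sigma$, gives the cubic $\beta D(t,x/\beta)$, which is that of $J$. Thus over the open subset of $\mathbb P^1_\tau\times\E$ where $J$ is smooth, $J$ is the Jacobian of the universal $\St$.

Since $\Sigma\times\E$ is flat over $\Z$ and reduced, the action on $\St_\Sigma$ may be checked at its generic points, which have characteristic~0. There $\iota$ is a free involution of a smooth genus one curve, hence translation by a rational point of order~2. The only such point is $x=0$, because $4x^2+D_2x+D_1$ has the non-square discriminant $16f_{rr}f_{ss}$. Our identification of the Jacobian with $J$ commutes with $\iota$ up to sign. The sign is $+$, since translations act trivially on Jacobians. So the identification descends to the $t$-line.

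(ii) After rescaling, the isomorphism is $x\mapsto x+r_2$, $y\mapsto y+r_1x+r_3$, where $r_i$ has degree at most $i$ in $t$. We must show that $r_2$ is a constant multiple of $\beta$. In characteristic $\ne2$, at each branch point $x$ vanishes at $\epsilon$ if the fiber is smooth, and at the node if it is not. So $r_2$ vanishes at both branch points.

In characteristic~2 we have $\beta=1$. From $a_3'=a_3+r_2a_1$ we get $r_2=\delta t+{\rm const}$ and $a'_{32}=a_{32}+\delta a_{11}$. The $t^6$ and $t^5$ terms of $ta_3^2+a_6$ then give $\deg r_3\le2$ and $\delta^2a_{11}^2=\delta a_{44}$. If the fiber at infinity is singular then $a_{44}=0$, so $\delta=0$. If it is smooth, then $\epsilon$ records the coefficient $a_{32}$ of $\tau^5$ in $\tau a_3$. As $r_3$ has degree at most 4 in $\tau$, matching the points $\epsilon$ gives $a'_{32}=a_{32}$, and again $\delta=0$.
\end{pf}

\noindent By (i), (d) and lemma~5, $Y(e)\in\PP_0$ for all $e\in\E$. The lemma also shows that in characteristic~0 the polynomial $D$ is determined by $S$ and the fibration $t$, up to a constant factor and the substitutions
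\begin{equation}\label{amb}
z\mapsto\lambda z+\mu,\qquad \beta\mapsto\kappa\beta^{\pm1}.
\end{equation}
In particular these data determine the isomorphism class of $Y(e)$.

\begin{lemma}
The period map identifies $\PP_0(\C)/G(\C)$ with $(\D-H)/\Gamma$. If $e\in\E(\C)$ defines $S$, then $Y(e)$ and $S$ have the same period.
\end{lemma}

\begin{pf}
The section and the components of an $I_4^*$ fiber span a primitive sublattice $U\oplus D_8(-1)$ of the K3 lattice, with complement $\Kh^e$. Every isometry of $\Kh^e$ extends to the K3 lattice, acting on $D_8$ by a diagram automorphism. By the Torelli theorem and the surjectivity of the period map for K3 surfaces, $\D/\Gamma$ therefore parametrizes elliptic K3 surfaces with a section and a primitive $D_8$ in the root lattice of one fiber. This fiber is larger than $I_4^*$ just if some algebraic root orthogonal to $U$ has nonzero projections to both $D_8(-1)^*$ and $(\Kh^e)^*$. Both projections then have norm $-1$. The norm $-1$ vectors of $(\Kh^e)^*$ are those of $\Kh$, and each is the projection of such a root of the K3 lattice. This proves the first claim.

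For the second, fix the standard isotropic pair $F_1,F_2$ in the Enriques lattice $U\oplus E_8(-1)$. Remove from a component of $\D$ the hyperplanes orthogonal to the vectors of $K$ of norm $-2$ or $-4$. What remains is a connected open set $\D'$, parametrizing marked Enriques surfaces without $(-2)$-curves, on which $F_1,F_2$ are half-fibers. Sending $\omega\in\D'$ to the period of $Y$ gives a holomorphic map $\psi:\D'\to\D/\Gamma$.

There are dominant rational maps from $\St$ to its Jacobian, from that to $J'$, and from $J'$ to $Y$. So for very general $\omega$ we have $\psi(\omega)=\Gamma\theta\omega$ for some similarity $\theta$ of $\Kh\otimes\Q$. There are only countably many $\theta$, so one of them works on all of $\D'$.

Suppose $\gamma\in\Gamma$ preserves $\D'$ and extends to an isometry of the K3 lattice that fixes $F_1$ and $F_2$. Then $\psi\circ\gamma=\psi$ by the Torelli theorem, so $\theta\gamma\theta^{-1}\in\Gamma$. This applies to the reflections in the norm $-1$ vectors of $\Kh$, which extend as reflections in roots of $K$. It also applies to the reflections in the roots of the summand $E_8(-1)$ of $\Kh$, which extend by acting on both copies of $E_8(-1)$ in the K3 lattice. Since $\Kh$ is unimodular, $\theta$ must carry all these vectors to multiples of vectors of norm $-1$ or $-2$.

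So after scaling, $\theta$ multiplies norms by 1 or 2. In the second case the roots of $E_8(-1)$ would go to multiples of norm $-1$ vectors. That is impossible, since two vectors of norm $-1$ in $\Kh$ cannot make an angle of $60^\circ$. Hence $\theta$ is an isometry carrying the norm $-1$ vectors of $\Kh$ into $\Kh$. These vectors span $\Kh$, so $\theta\in\Gamma$. This proves the claim on a dense subset of $\E(\C)$, and continuity gives the rest.
\end{pf}

\noindent By Allcock's theorem and the Lefschetz principle, we now have the bijection of theorem~2 over every $k$ of characteristic~0.

\begin{lemma}
The morphism $m:G\times\E\to\PP_0$ given by $m(\gamma,e)=\gamma\cdot Y(e)$ is flat.
\end{lemma}

\begin{pf}
Source and target are smooth over $\Z$, of relative dimensions 29 and 21. So it suffices to show that the fibers over an uncountable field $k$ have dimension at most~8. By lemmas~1(i) and~4, it is enough that only countably many triples $(S,F_1,F_2)$ give rise to a given $Y$.

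The K3 surface birational to $J'$ is a torsor under $Y$ of order at most~2. By (d), (e) and lemma~1(iii), there are finitely many possibilities for it. Each has countably many elliptic fibrations. Given the fibration $t$, there are finitely many possibilities for the cover $\tau\mapsto t$. Indeed it branches only under singular fibers, and it is determined by its branch points and the requirement that the twist be semistable there. This determines the pullback of $J$ to the $\tau$-line. That pullback is a K3 surface, and in characteristic~2 it is ordinary, having Hasse invariant $a_{11}$. Since $\St$ is a torsor under it of order at most~2, there are finitely many choices for $\St$. Each has countably many involutions and divisor classes.
\end{pf}

\noindent We will use flatness in the following form. Given a point of $\PP_0(R)$ and a preimage under $m$ of its reduction, there is a preimage over $R$ through the given one.

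\begin{lemma}
If $v\in\V(k)$ and $Y(v)\in\PP_0(k)$, then $Y(v)$ is $G(k)$-equivalent to $Y(e)$ for some $e\in\E(k)$.
\end{lemma}

\begin{pf}
By lemma~5, $J$ is a rational elliptic surface. At each branch point let $L/L_0$ be the quadratic extension of complete local fields given by $\tau$. We will choose $Q\in J(L)$ with $\iota Q=-Q$. This cocycle defines a local torsor. Over $L$ the torsor becomes $J$, with the involution $P\mapsto\iota P+Q$.

Suppose first that the fiber of $J$ is smooth. The fiber of $J'$, in the coordinates $(z,y)$, is then a smooth parabola: its equation is linear in $z$, with nonzero coefficient. By Hensel's lemma $J'$ has an $L_0$-point with integral coordinates. Let $Q$ be its image under \eqref{twist}. Then $\iota Q=-Q$, and $Q$ restricts to $\epsilon$ on $\Sigma$. So the involution acts over $\Sigma$ as translation by $\epsilon$, and is free.

If the fiber has type $I_n$, then $J$ is a Tate curve over $L_0$. The norm $L^*\to L_0^*$ is surjective since $k$ is algebraically closed, so we may take for $Q$ an element whose norm is the Tate parameter. The involution turns the $2n$-gon over $L$ halfway around, and again is free.

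By (d) there is a global torsor with these local invariants and no others. Let $\St$ be the minimal model of its pullback to the $\tau$-line. It has no multiple fibers and $\chi(\OO)=2$, so it is a K3 surface, and $\iota$ acts freely on it. By (a), (b) and lemma~4, the quotient is defined by some $e\in\E(k)$, whose first coordinate we may take to be $\tau$. By lemma~6(i), $v$ and the image of $e$ in $\V$ satisfy the hypothesis of lemma~6(ii). Now apply lemma~1.
\end{pf}

\begin{pf}[Proof of theorem 2]
Set $Y(S)=Y(e)$ for any $e\in\E(k)$ defining $S$. Such an $e$ exists by (a), (b) and lemma~4. If $e'$ is another, extend both over one smooth model of $S$. The resulting points of $\PP_0(R)$ are equivalent over ${\rm Frac}\,R$ by lemma~7, hence over $R$ by lemma~1(iv). So $Y(S)$ is well-defined and commutes with reduction. It commutes with field embeddings because our formulas have integer coefficients. Part (i) is lemma~7.

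Suppose $e,e'$ define $S,S'$ and $Y(S)=Y(S')$. Lift $e$ to $\E(R)$. By lemma~8 we can lift $e'$ so that the two lifts have equivalent images in $\PP_0(R)$. They then define isomorphic surfaces in characteristic~0, and (c) gives $S\cong S'$. This proves injectivity.

For surjectivity we produce a family of points of $\V$ over a finite cover of $\PP$. Let $L$ be a sufficiently large finite extension of the function field of $\PP$. The generic member $Y_L$ of $\PP$ equals $Y(S_L)$ for an Enriques surface $S_L$ over $L$. Choose an equation for $S_L$. Let $F$ be a half-fiber of $t$, and $D$ the polynomial \eqref{D}.

We normalize $D$, always rescaling to keep its leading term $4\beta^2z^3$. By a substitution in $z$, arrange that the associated Jacobian is isomorphic to $Y_L$ over the $z$-line. By a substitution $\beta\mapsto\kappa\beta$, arrange that $\phi(0)=0$. Then choose $a_1$ and $a_3$ so that $a_1^2$ agrees with $D_2$ in degrees 0 and~2, and $a_3^2$ agrees with $D_0$ in degrees 0, 2 and~4. This gives $v\in\V(L)$. We claim that $v$ extends to a morphism $\PP'\to\V$, where $\PP'$ is the normalization of $\PP$ in $L$.

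Since $\V$ is affine, it suffices to check this over each codimension one point of $\PP'$. Let $R$ dominate its local ring. The image of $m$ is open, contains $\PP_0\otimes\Q$, and meets every fiber over $\Z$. Also $\PP-\PP_0$ has codimension~9, by lemma~1. So the image of $m$ contains all codimension one points of $\PP$. By lemma~8, the theorem in characteristic~0, and (c), $S_L$ has a smooth model over $R$.

Choose an ample class $N$ on $S_L$ and an integer $j>NF$. By (c) we may suppose that $N+jF$ is nef on the closed fiber. Then so is $F$. For a $(-2)$-curve $E$ with $FE<0$ would satisfy $NE\ge j$. The Gram determinant of $N,F,E$ would then be
$$2(NF)^2+2(NF)(NE)(FE)-N^2(FE)^2<0,$$
contrary to the Hodge index theorem. By (a) and lemma~4, the fibration $|2F|$ therefore comes from a point of $\E(R)$. Its polynomial $D'$ is {\it good}, meaning that it comes from a point of $\V(R)$.

Now $D$ is obtained from $D'$ by substitutions \eqref{amb}, and we check that these preserve goodness. By lemma~1(ii) and (iv), $\lambda$ is a unit and $\mu$ is integral. The substitution $\beta\mapsto\beta^{-1}$ is $t\mapsto-t/(1+4t)$, which acts integrally on quartic forms and is congruent to $t\mapsto-t$ modulo~4. So we may suppose that only $\beta\mapsto\kappa\beta$ remains. This is $t\mapsto\kappa t+\gamma$ with $\kappa=1+4\gamma$. Since $\phi(0)=0$, the number $\gamma$ is a root of the quartic $\phi'$ attached to $D'$. Both factors in \eqref{Phi} are units for $\phi'$. So its roots $\gamma_i$ are integral, and $\prod(1+4\gamma_i)=4^4\phi'(-1/4)/\phi'_4$ is a unit. Hence $\gamma\in R$ and $\kappa\in R^*$, and $D$ is good.

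Thus $D$ has some integral square root modulo~4. In a valuation ring, $x^2\equiv x'^2\pmod4$ implies $x\equiv x'\pmod2$. Applying this to the five coefficients of $a_1$ and $a_3$ shows that $a_1z+a_3$ is integral and congruent to that square root modulo~2. So $v\in\V(R)$, proving the claim.

By lemma~1(iv), the element of $G(L)$ relating $Y(v)$ to $Y_L$ also extends over $\PP'$. Since $\PP'\to\PP$ is surjective, every point of $\PP_0(k)$ is equivalent to $Y$ of a point of $\V(k)$. Lemma~9 completes the proof of surjectivity.

In (ii), ``only if'' follows from lemma~4. For the converse, $m$ is now known to be flat and surjective. So a point of $\PP_0(R)$ lifts to $G\times\E$, and (c) provides the smooth model.
\end{pf}

\noindent Liedtke and Matsumoto ([16], sec.~3) showed that good reduction of an Enriques surface is not detected by the Galois action on its cohomology, or on that of its K3 cover. Part (ii) gives a criterion that does detect it. We draw two further consequences.

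\begin{corollary}
In characteristic $2$, the isomorphism classes of ordinary Enriques surfaces are in bijection with those of ordinary elliptic K3 surfaces with a section and a marked fiber of type $II^*$. The ten coefficients of \eqref{two} form a complete set of invariants, and they take exactly the values in $k^{10}$ that are not on the $d_6$-axis.
\end{corollary}

\begin{pf} Combine theorem~2 with lemma~1(iii). \end{pf}

\noindent The section and the $II^*$ fiber span the even unimodular lattice $II_{1,9}$, whose complement in the K3 lattice is $II_{2,10}$. In this sense the period lattice becomes even at the prime~2, and the non-ordinary locus takes over the role of $H$. Liedtke [15] proved that this component of the moduli space is irreducible and unirational.

\begin{corollary}
For every prime power $q$, exactly $q^{10}-q$ isomorphism classes of non-simply connected Enriques surfaces over $\overline{\F}_q$ are fixed by the $q$-power Frobenius.
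\end{corollary}

\begin{pf}
For even $q$ this follows from corollary~10. For odd $q$, the scheme $\PP$ has $q^{20}(q-1)$ points over $\F_q$. The group $G$ is connected, acts with finite stabilizers, and has $q^{10}(q-1)$ points. By Lang's theorem each Frobenius-stable orbit has $|G(\F_q)|$ rational points, so there are $q^{10}$ such orbits. By lemma~1(ii), those outside $\PP_0$ correspond to the $q$ values of $\alpha^2$.
\end{pf}

Our last result compares $\PP_0$ with the Shimura variety. Let $k$ have odd characteristic $p$ and let $W$ be its Witt ring. Let $\Gamma^+\subset\Gamma$ preserve a component $\D^+$ of $\D$, and let $\Gamma'\subset\Gamma^+$ be a neat principal congruence subgroup of 2-power level. Since $\Kh$ is unimodular, $\D^+/\Gamma'$ has a smooth canonical model $\X'$ over $W$. Maps to the generic fiber of $\X'$ from that of a smooth $W$-scheme extend, provided they lift to all levels prime to $p$ [12]. The Hodge bundle on $\X'$ is ample ([18], sec.~4), and the closed fiber is irreducible ([19], cor.~4.1.11). The quotient $\X$ of $\X'$ by $\Gamma^+/\Gamma'$ is the canonical model of $\D/\Gamma$. Let $\UU\subset\X$ be the complement of the closure of $H/\Gamma$.

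\begin{theorem}
Let $S$ be an Enriques surface over a field $k$ of odd characteristic. The period of any lift of $S$ to characteristic $0$ reduces to a point of $\UU(k)$ depending only on $S$. This defines a bijection from the isomorphism classes of Enriques surfaces over $k$ onto $\UU(k)$.
\end{theorem}

\begin{pf}
Borcherds [5] constructed an automorphic form vanishing exactly on $H$. A power of it is a section of a power of the Hodge bundle. By Koecher's principle it is determined up to a scalar by its divisor, so we may take it to be defined over $W[1/p]$. Since the closed fiber of $\X'$ is irreducible, we may scale it so that its divisor has no vertical component. Hence $\UU$ is quasi-affine. That is, it is open in $\overline\UU={\rm Spec}\,\OO(\UU)$.

Let $Z$ be the base of a versal deformation of $S$ over $W$, which is smooth by (b). Its period map extends to $Z\to\X'$. Compose this with the natural map to the canonical model for K3 surfaces of degree~4. The result is the period map of the K3 covers, quasi-polarized by $F_1+F_2$. The K3 period map is \'etale ([17], sec.~5), and $H^1(T_S)$ is a summand of $H^1(T_{\St})$. So $Z\to\X'$ is unramified, hence \'etale. On $Z$, Borcherds's form has no zeros in characteristic~0 and is nonzero modulo $p$, so it has no zeros at all.

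Thus $S$ has a well-defined period in $\UU(k)$, and every lift of this period to $\UU(R)$ comes from a lift of $S$. The same lifting property holds in residue characteristic~0, by the local Torelli theorem. Injectivity follows from (c), as in the proof of theorem~2.

A function on $\UU$ pulls back to a function on the generic fiber of $\PP_0\otimes W$. By theorem~2(ii) it is regular at the generic point of the closed fiber, and therefore on all of $\PP\otimes W$. This gives $\pi:\PP\otimes W\to\overline\UU$, which carries $Y(S)$ to the period of $S$.

We claim that $\pi^{-1}(\UU)=\PP_0\otimes W$. Every point of $\PP-\PP_0$ lifts to characteristic~0 within $\PP-\PP_0$, by lemma~1(ii). So if the claim failed, the open set $\pi^{-1}(\UU)$ would contain a point $b\notin\PP_0$ of characteristic~0. Choose an $R$-point of $\PP$ that reduces to $b$ and has generic point in $\PP_0$. Its image lies in $\UU(R)$, so the corresponding Enriques surface has a smooth model. Theorem~2(ii) and lemma~1(iv) then give $b\in\PP_0$, a contradiction.

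Finally, take the Enriques surface over the generic point of $\UU$, and put its equation $Y$ in the normal form of lemma~1. This is possible over a finite extension of the function field; let $\UU'$ be the normalization of $\UU$ in that extension. Every codimension one point of $\UU$ is the period of an Enriques surface. In characteristic~0 this is Allcock's theorem, and at the generic point of the closed fiber it follows from \'etaleness. By the lifting property and theorem~2(ii), $Y$ is equivalent to an integral equation at each codimension one point of $\UU'$. The normal form is then integral too, since the equations \eqref{monic} have unit leading coefficients. So it defines a morphism $\UU'\to\PP\otimes W$, whose composition with $\pi$ is the surjection $\UU'\to\UU$. By the claim its image lies in $\PP_0$. Now theorem~2 shows that every point of $\UU(k)$ is a period.
\end{pf}

\noindent The injectivity here is a short step from Madapusi Pera's work [17]. The substance of the theorem is the surjectivity, which needs no lower bound on $p$ and no hypothesis on semistable reduction. For K3 surfaces in large characteristic, surjectivity was proved by Matsumoto [21].

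\medskip
{\it Notes:} The simply connected Enriques surfaces, which exist only in characteristic~2, lie outside our period space. They lift to characteristic~0 by [15], but by theorem~2(ii) and the Matsusaka--Mumford theorem the periods of their lifts have no reduction in $\PP_0$. So the hypothesis in theorem~2 cannot be dropped for this period map; see [8] for a different one. Our theorems concern geometric points and their specializations, and make no claim about the moduli stacks. We have not compared the fiber of $\PP_0$ at~2 with a Shimura variety.

The first claim of lemma~7 is essentially Kond\=o's [13]. The angle argument for the second uses the orthogonality of norm $-1$ vectors noted by Allcock ([1], cor.~5). The involutions in lemma~9 are local versions of a construction due to Kond\=o and developed by Hulek and Sch\"utt [11].

\bigskip
\noindent{\bf References}

\begin{itemize}\small\itemsep0pt
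\item[{[1]}] D. Allcock. The period lattice for Enriques surfaces. {\it Math. Ann.}, 317:483--488, 2000. arXiv:math/9905166.
\item[{[2]}] M. Artin. Algebraic construction of Brieskorn's resolutions. {\it J. Algebra}, 29:330--348, 1974.
\item[{[3]}] K. Behrens. The moduli space of marked supersingular Enriques surfaces. arXiv:2001.09041.
\item[{[4]}] S. Bloch and K. Kato. $p$-adic \'etale cohomology. {\it Publ. Math. IH\'ES}, 63:107--152, 1986.
\item[{[5]}] R. E. Borcherds. The moduli space of Enriques surfaces and the fake monster Lie superalgebra. {\it Topology}, 35:699--710, 1996.
\item[{[6]}] F. Cossec and I. Dolgachev. {\it Enriques Surfaces I}. Birkh\"auser, 1989.
\item[{[7]}] J. Cremona, T. Fisher and M. Stoll. Minimisation and reduction of 2-, 3- and 4-coverings of elliptic curves. {\it Algebra Number Theory}, 4:763--820, 2010.
\item[{[8]}] T. Ekedahl, J. M. E. Hyland and N. I. Shepherd-Barron. Moduli and periods of simply connected Enriques surfaces. arXiv:1210.0342.
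\item[{[9]}] T. Fisher. The invariants of a genus one curve. {\it Proc. London Math. Soc.}, 97:753--782, 2008.
\item[{[10]}] E. Horikawa. On the periods of Enriques surfaces. I, II. {\it Math. Ann.}, 234:73--88 and 235:217--246, 1978.
\item[{[11]}] K. Hulek and M. Sch\"utt. Enriques surfaces and Jacobian elliptic K3 surfaces. {\it Math. Z.}, 268:1025--1056, 2011.
\item[{[12]}] M. Kisin. Integral models for Shimura varieties of abelian type. {\it J. Amer. Math. Soc.}, 23:967--1012, 2010.
\item[{[13]}] S. Kond\=o. The rationality of the moduli space of Enriques surfaces. {\it Compositio Math.}, 91:159--173, 1994.
\item[{[14]}] R. Laface and S. Tirabassi. On ordinary Enriques surfaces in positive characteristic. arXiv:1908.09700.
\item[{[15]}] C. Liedtke. Arithmetic moduli and lifting of Enriques surfaces. {\it J. reine angew. Math.}, 706:35--65, 2015.
\item[{[16]}] C. Liedtke and Y. Matsumoto. Good reduction of K3 surfaces. {\it Compositio Math.}, 154:1--35, 2018.
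\item[{[17]}] K. Madapusi Pera. The Tate conjecture for K3 surfaces in odd characteristic. {\it Invent. Math.}, 201:625--668, 2015.
\item[{[18]}] K. Madapusi Pera. Integral canonical models for Spin Shimura varieties. {\it Compositio Math.}, 152:769--824, 2016.
\item[{[19]}] K. Madapusi Pera. Toroidal compactifications of integral models of Shimura varieties of Hodge type. {\it Ann. Sci. \'Ec. Norm. Sup\'er.}, 52:393--514, 2019.
\item[{[20]}] G. Martin, G. Mezzedimi and D. C. Veniani. On extra-special Enriques surfaces. arXiv:2201.05481.
\item[{[21]}] Y. Matsumoto. Good reduction criterion for K3 surfaces. {\it Math. Z.}, 279:241--266, 2015.
\item[{[22]}] T. Matsusaka and D. Mumford. Two fundamental theorems on deformations of polarized varieties. {\it Amer. J. Math.}, 86:668--684, 1964.
\item[{[23]}] Y. Namikawa. Periods of Enriques surfaces. {\it Math. Ann.}, 270:201--222, 1985.
\end{itemize}

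\end{document}
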